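\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[A circle theorem for fortress weights]{A circle theorem and the gas
phase for alternating sign arrays with fortress weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give each non--zero entry of an alternating sign matrix the weight $u$ or $v$,
according to its sign and the parity of its position. For $uv=2$ these weights
count perfect matchings of fortress graphs. In general they define the
$F$--model in a staggered field, which has not been solved. We prove a
Lee--Yang circle theorem for this model for all $uv\ge2$. It holds on every
planar graph of degree four, and in this generality the bound $2$ is sharp. We
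deduce that for $uv\ge2$ any difference between $u$ and $v$, however small,
produces a gas phase: with flat boundary values the heights stay bounded and
correlations decay exponentially, and the surface tension has a conical
singularity. The method also gives a sharp lower bound for the spectral gap of
the antiferromagnetic XXZ chain in a staggered field.
\end{abstract}
\maketitle

A square matrix $(a_{ij})$ with entries $0,1,-1$ is an alternating sign matrix
if the non--zero entries of every row and of every column read
$1,-1,1,\dots,1$. It is encoded by its heights
$h(i,j)=i+j-2\sum_{k\le i,\,l\le j}a_{kl}$, where $i,j\ge0$. Here is such a
matrix together with its heights:
$$
\begin{pmatrix}0&1&0&0\\1&-1&1&0\\0&0&0&1\\0&1&0&0\end{pmatrix},
\qquad
\begin{pmatrix}0&1&2&3&4\\1&2&1&2&3\\2&1&2&1&2\\3&2&3&2&1\\4&3&2&1&0
\end{pmatrix}.
$$
Call $(i,j)$ even or odd according to the parity of $i+j$. We give the weight
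$u$ to each $-1$ in even position and each $1$ in odd position, the weight $v$
to all other non--zero entries, and the weight $1$ to each zero. The product of
the weights in the example is $u^5v$.

For $(u,v)=(2,1)$ the weighted enumeration counts perfect matchings of a
fortress. It equals $5^{n^2}$ for matrices of order $2n$ \cite{Yang}, and
Eisenk\"olbl \cite{Eis} showed that it equals $3^n5^{\binom n2}$ for Propp's
halved matrices. The whole curve $uv=2$ is a dimer model. Its best known feature
is a gas phase, in which the heights hardly fluctuate and distant entries are
almost independent \cite{KOS,CJ}. For general $u$ and $v$ we obtain the
$F$--model in a staggered electric field \cite{LW}. It is exactly solvable for
$u=v$ and for $uv=2$ \cite{Baxter}, and no solution is known elsewhere. In this
article we show that the gas phase exists for all $uv\ge2$ with $u\ne v$.

Phases are defined by the local rules, so we pass to the whole plane. A
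\emph{height function} is a map $h:\ZZ^2\to\ZZ$ with
$h(i,j)\equiv i+j\pmod2$ whose values at neighbouring sites differ by one. The
unit square with corners $(i-1,j-1)$ and $(i,j)$ is called a \emph{cell}. It
carries the entry
$$a_{ij}=\tfrac12\bigl(h(i-1,j)+h(i,j-1)-h(i-1,j-1)-h(i,j)\bigr),$$
which is weighted as above. Shifting the sites and the heights by one
interchanges $u$ and $v$, so we may suppose that $u\ge v$. The \emph{flat}
height function is $0$ on even sites and $-1$ on odd sites. All its cells have
weight $u$.

Let $\Lambda\subset\ZZ^2$ be a finite set with connected complement. To a height
function that is flat outside $\Lambda$ we assign the product of the weights of
the cells with a corner in $\Lambda$. We write $Z_\Lambda$ for the sum of these
products and $\PP_\Lambda$ for the resulting probability measure. For example,
the alternating sign matrices of order $4m+3$ that vanish outside the central
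diamond $|i-2m-2|+|j-2m-2|\le2m+1$ are of this kind, up to a shift of the heights.

Our first theorem holds on more general graphs. A \emph{net} is a finite
directed graph drawn in the plane with smooth edges, subject to the following
rule. At each vertex at most two edges arrive, from opposite sides along one
line, and at most two edges leave, to opposite sides along the perpendicular
line. A set $S$ of edges is \emph{balanced} if it contains as many incoming as
outgoing edges at each vertex. At a vertex $p$ it then has one of four shapes,
to which we assign weights:
$$
\begin{array}{c|cccc}
S\text{ at }p&\text{no edge}&\text{a left turn}&\text{a right turn}
&\text{four edges}\\ \hline
w_p(S)&u_p&\alpha_p&\beta_p&v_p
\end{array}
$$
Here $u_p\neq0$ and $v_p$ are complex, while $\alpha_p,\beta_p\ge0$ and
$\rho_p=(\alpha_p^2+\beta_p^2)^{1/2}>0$. With a variable $z_e$ for each edge, we
put
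$$Z_G(z)=\sum_{S\text{ balanced}}\ \prod_pw_p(S)\prod_{e\in S}z_e .$$

Every plane graph with all degrees four can be drawn as a net: colour the faces
like a chessboard and direct each edge so that a black face is on its left.
Reversing the edges of $S$ turns the balanced sets into the configurations of
the six--vertex model, and the $z_e$ describe the staggered field.

\begin{theorem}\label{zeros}
Let $G$ be a net, and let $R_p$ be the smallest absolute value of a root of
$u_p+2\rho_p\zeta+v_p\zeta^2$. Then $Z_G(z)\neq0$ provided that $|z_e|<R_p$
whenever the edge $e$ ends at $p$.

In particular, suppose that all degrees are four and that $u_p=v_p=c_p>0$ with
$c_p^2\ge\alpha_p^2+\beta_p^2$ for all $p$. Then all zeros of
$Z_G(\zeta,\dots,\zeta)$ lie on the unit circle.
\end{theorem}

\begin{remark}
The last condition cannot be weakened. Two vertices with the same weights,
joined by four edges, give $c^2(1+\zeta^4)+2(\alpha^2+\beta^2)\zeta^2$. The zeros
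of this polynomial leave the circle as soon as $c^2<\alpha^2+\beta^2$.

The circle theorem was known for $c\ge\alpha+\beta$, that is, in the ordered
regime and on its boundary, by the work of Suzuki and Fisher \cite{SF} and of
Chang, Wang and Wu \cite{CWW}. In that range the polynomial of a single vertex
already has no zeros with all $|z_e|<1$. For smaller $c$ this is false, so the
proof cannot proceed vertex by vertex alone.
\end{remark}

For height functions we will have $\alpha_p=\beta_p=1$. For $u,v>0$ the number
$R_p$ then becomes
$$
R=\begin{cases}\sqrt{u/v}&\text{if }uv\ge2,\\[2pt]
u\big/\bigl(\sqrt2+\sqrt{2-uv}\bigr)&\text{if }uv<2.\end{cases}
$$
We have $R>1$ if and only if
\begin{equation}\label{region}
u>v\quad\text{and}\quad u+v>2\sqrt2 .
\end{equation}
For $uv\ge2$ the second inequality follows from the first.

\begin{theorem}\label{gas}
Let $u,v>0$ satisfy \eqref{region}. Then the following hold, with constants that
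do not depend on $\Lambda$.
\begin{enumerate}
\item[(i)] For $0<t<\log R$ there is a constant $C$ such that
$$\PP_\Lambda(|h(x)|\ge m)\le Ce^{-tm/2}$$
for all sites $x$ and all $m\ge0$.
\item[(ii)] For every $k$ there is a constant $C$ such that
$$|\PP_\Lambda(A\cap B)-\PP_\Lambda(A)\PP_\Lambda(B)|\le CR^{-D}$$
whenever $A$ and $B$ are determined by two sets of at most $k$ entries at
distance $D$ from each other.
\item[(iii)] As $\Lambda$ increases to $\ZZ^2$, the probability of any event
determined by finitely many entries converges, and the limit does not depend on
the sequence of sets. Along squares, $|\Lambda|^{-1}\log Z_\Lambda$ converges.
All these limits are analytic functions of $(u,v)$ in the region \eqref{region}.
\end{enumerate}
\end{theorem}

\begin{remark}
For $u=v\in[1,2]$ the variance of the heights grows logarithmically \cite{DKMO},
and for $u=v>2$ it stays bounded \cite{GP}. Thus, in the range $uv\ge2$, the
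heights are rough exactly on the segment $\sqrt2\le u=v\le2$, and there is no
phase transition off the diagonal. For $uv$ close to $2$ one can also use
renormalization; see \cite{GMT} for the closely related model of weakly
interacting dimers. Theorem~\ref{gas} needs no small parameter.
\end{remark}

The next theorem compares arbitrary boundary values with flat ones. Prescribe
heights $g$ on the boundary of a rectangle of cells. Let $Z^g$ be the weighted
enumeration of the height matrices with this boundary, and let $Z^0$ be the same
sum for the flat boundary.

\begin{theorem}\label{cusp}
Let $u,v>0$ satisfy \eqref{region}. If each of the arrays counted by $Z^g$ has
at least $m$ zero entries, then
$$Z^g\le R^{-m}Z^0 .$$
In particular, for $N\times N$ squares with $g(i,j)=pi+qj+o(N)$ uniformly on the
boundary,
$$\limsup_{N\to\infty}\frac1{N^2}\log\frac{Z^g}{Z^0}
\le-\max(|p|,|q|)\log R .$$
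\end{theorem}

\begin{remark}
The second statement says that the surface tension has a conical singularity at
slope zero, which is the mark of a gas phase in \cite{KOS}. We leave two
questions open. We do not treat weak staggering for $uv<2$, in particular near
the plain enumeration $u=v=1$. We also do not prove that the singularity
produces a macroscopic flat region in a random alternating sign matrix with the
usual boundary, as it does for $uv=2$. (For limit shapes in the case $u=v$, see
\cite{Bufetov}.)
\end{remark}

Finally, Theorem~\ref{zeros} applies to the quantum version of the model. Below,
$S^x_j,S^y_j,S^z_j$ are the usual operators of spin $\frac12$ on the $j$th
factor of $(\mathbb C^2)^{\otimes L}$.

\begin{theorem}\label{xxz}
Let $L\ge2$, $\Delta\ge0$ and $\eta>0$. The two lowest eigenvalues $E_0\le E_1$,
counted with multiplicity, of
$$H=\sum_{j=1}^{L-1}\bigl(S^x_jS^x_{j+1}+S^y_jS^y_{j+1}
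+\Delta S^z_jS^z_{j+1}\bigr)-\eta\sum_{j=1}^L(-1)^jS^z_j$$
satisfy $E_1-E_0\ge\eta$.
\end{theorem}

\begin{remark}
For $\Delta=0$ the chain consists of free fermions and the gap tends to $\eta$
as $L\to\infty$. So the bound is best possible.
\end{remark}

We prove the four theorems in the order stated. The proof of
Theorem~\ref{zeros} uses a determinant of the type introduced by Kac and Ward
\cite{KW}; Lis \cite{Lis} used norm bounds for such matrices to exclude zeros
for the Ising model. We then apply Asano's contraction \cite{Asano}, in the form
given by Ruelle \cite{Ruelle}. The new point is to start the contraction from
the determinant of the whole graph. The idea of deriving exponential decay from
the absence of zeros goes back to Penrose and Lebowitz \cite{PL}.

\begin{proof}[Proof of Theorem~\ref{zeros}]
We begin with special weights. Let $Z^*_G$ be the polynomial obtained by using
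the weights $(1,\alpha_p/\rho_p,\beta_p/\rho_p,1)$ in place of
$(u_p,\alpha_p,\beta_p,v_p)$.

\begin{lemma}\label{det}
We have $Z^*_G(z)\ne0$ if $|z_e|<1$ for all $e$.
\end{lemma}

\begin{proof}
Let $\theta_e$ be the signed angle through which the tangent turns along the
edge $e$, and let $\omega=\exp(i\pi/4)$. We define a matrix $M$ whose rows and
columns are indexed by the edges. If $e$ ends at the vertex $p$ at which $f$
begins, we put
$$
M_{ef}=\frac{\exp(i\theta_e/2)}{\rho_p}\cdot
\begin{cases}\alpha_p\,\omega&\text{if $e,f$ form a left turn,}\\
\beta_p\,\bar\omega&\text{if $e,f$ form a right turn.}\end{cases}
$$
All other entries are zero. Each edge ends at one vertex and begins at one
vertex. Hence, after reordering rows and columns and removing the phases
$\exp(i\theta_e/2)$, the matrix $M$ is a direct sum of submatrices of the blocks
$$\frac1{\rho_p}\begin{pmatrix}\alpha_p\omega&\beta_p\bar\omega\\
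\beta_p\bar\omega&\alpha_p\omega\end{pmatrix}.$$
These blocks are unitary, because $\omega^2+\bar\omega^2=0$. Therefore
$\|M\|\le1$, and $\det(I-\operatorname{diag}(z)M)\ne0$ if all $|z_e|<1$.

We claim that this determinant equals $Z_G^*(z)$. It is a sum over collections
of directed cycles that use each edge at most once, where a cycle
$e_1,\dots,e_k$ contributes the factor
$$-z_{e_1}\cdots z_{e_k}\,M_{e_1e_2}M_{e_2e_3}\cdots M_{e_ke_1}.$$
If a cycle visits a vertex twice, then it passes through two opposite corners.
So it becomes a simple closed curve when its corners are rounded off, and its
tangent turns through $\pm2\pi$ in total. The phases of the entries of $M$ thus
multiply to $\exp(\pm i\pi)=-1$, which cancels the sign. What remains is a factor
$\alpha_p/\rho_p$ for each left turn and $\beta_p/\rho_p$ for each right turn.

The edges of a collection form a balanced set $S$. Conversely, the collections
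with edge set $S$ are obtained by choosing either two left turns or two right
turns at each vertex where $S$ has four edges. The two choices together
contribute $(\alpha_p^2+\beta_p^2)/\rho_p^2=1$. This proves the claim.
\end{proof}

The second lemma allows us to change the weights.

\begin{lemma}\label{product}
Suppose that $P=A+Bz_1+Cz_2+Dz_1z_2$ has no zeros with $|z_1|,|z_2|<1$, and that
$u+2\rho\zeta+v\zeta^2$ has no zeros with $|\zeta|<R$. Then
$$uA+\rho Bz_1+\rho Cz_2+vDz_1z_2$$
has no zeros with $|z_1|,|z_2|<R$.
\end{lemma}

\begin{proof}
By the Grace--Walsh--Szeg\H o theorem \cite{Walsh}, if a symmetric polynomial
has degree at most one in each variable, then every value that it takes with all
variables in a given disc is also taken with all variables equal and in that
disc. Hence $Q=u+\rho(y_1+y_2)+vy_1y_2$ has no zeros with $|y_1|,|y_2|<R$.

Next, suppose that $k_0+k_1x+k_2y+k_3xy\neq0$ for $|x|<1$ and $|y|<R$. Putting
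$y=Rx$ and considering the product of the roots in $x$, we find that $k_0\ne0$
and $|k_3|R\le|k_0|$. Hence the contracted polynomial $k_0+k_3z$ has no zeros
with $|z|<R$.

Apply this contraction to $P(x_1,x_2)Q(y_1,y_2)$, first to the pair $(x_1,y_1)$
and then to the pair $(x_2,y_2)$. The result is the polynomial in the statement.
\end{proof}

Now take a vertex $p$, and apply Lemma~\ref{product} to the variables of the
edges ending at $p$, keeping all other variables fixed. (If an edge is missing,
then $P$ does not depend on the corresponding variable.) The term of a balanced
set is multiplied by $u_p$, $\rho_p$ or $v_p$ according to whether the set has
$0$, $1$ or $2$ edges ending at $p$. So the weights at $p$ become
$(u_p,\alpha_p,\beta_p,v_p)$, and the admissible radius for these edges changes
from $1$ to $R_p$. Every edge ends at exactly one vertex. Starting from
Lemma~\ref{det} and treating each vertex once, we obtain the first assertion.

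If $u_p=v_p=c_p\ge\rho_p$, then both roots of $c_p+2\rho_p\zeta+c_p\zeta^2$ lie
on the unit circle, so $R_p=1$. If moreover all degrees are four, then the
complement of a balanced set is balanced and has the same weight. Thus the zeros
of $Z_G(\zeta,\dots,\zeta)$ are symmetric under $\zeta\mapsto1/\zeta$, and none
of them lies inside the circle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gas}]
We first translate height functions into balanced sets. Let $\mathcal L$ be the
square lattice whose vertices are the centres of the cells. Each of its edges
separates an even site from an odd site, and we direct it so that the odd site
is on its left. Every finite subgraph of $\mathcal L$ is a net.

Given $h$, call an edge \emph{occupied} if the odd site next to it is higher
than the even one. Put $\kappa=\lceil h/2\rceil$. Across an edge, the difference
$\kappa(\text{odd site})-\kappa(\text{even site})$ is $1$ if the edge is occupied
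and $0$ otherwise. The increments of $\kappa$ around a cell add up to zero, and
this says exactly that the occupied edges are balanced at that cell. If
$d\in\{0,1,2\}$ is the number of occupied edges ending at a cell, then the
weight of the cell is $u$, $1$ or $v$, respectively. Its entry is zero if and
only if $d=1$.

Let $E$ be the set of edges that are next to a site of $\Lambda$. A balanced
subset of $E$ determines $\kappa$ up to a constant. Moreover, $\kappa$ is
constant outside $\Lambda$, because the complement of $\Lambda$ is connected.
Hence the balanced subsets of $E$ correspond bijectively to the height functions
that are flat outside $\Lambda$.

For a finitely supported vector $z$, indexed by the edges of $\mathcal L$, let
$Z(z)$ be the polynomial of any net in $\mathcal L$ containing the support, with
weights $(u,1,1,v)$, divided by its constant term. This does not depend on the
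net. The measure $\PP_\Lambda$ corresponds to the indicator vector $z=\one_E$.
We allow complex $u$ and $v$, with $R$ defined as in Theorem~\ref{zeros}. By
that theorem, $Z(z)\ne0$ for $\|z\|_\infty<R$. For such $z$ and an edge $e$ we
define $q_e(z)$ by
$$1+q_e(z)=\frac{Z(z)}{Z(z)|_{z_e=0}} .$$
As a function of $z_e$, the right--hand side is affine and has no zero with
$|z_e|<R$. Therefore
\begin{equation}\label{qbound}
|q_e(z)|\le|z_e|/R<1 .
\end{equation}
In measuring distances we identify an edge with its midpoint. Two edges with a
common vertex are at distance at most $1$.

\begin{lemma}\label{local}
Let $\|z\|_\infty,\|z'\|_\infty\le r<R$, and suppose that $z_f=z'_f$ for all
edges $f$ with $|f-e|<D$, where $D\ge0$. Then
$$|q_e(z)-q_e(z')|\le2(r/R)^{D+1}.$$
\end{lemma}

\begin{proof}
If the support of $z$ consists of two parts without a common vertex, then $Z(z)$
is the product of the polynomials of the two parts. Hence every monomial in the
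Taylor series of $\log Z$ has connected support. The series of $\log(1+q_e)$
consists of those monomials that contain $z_e$. So every monomial of $q_e$ has
connected support containing $e$. If it involves an edge at distance at least
$D$ from $e$, then its degree is at least $D+1$.

Consequently the function $\zeta\mapsto q_e(\zeta z)-q_e(\zeta z')$ vanishes at
$0$ to order at least $D+1$. It is analytic for $|\zeta|<R/r$, and it is bounded
by $2$ there because of \eqref{qbound}. The Schwarz lemma at $\zeta=1$ gives the
result.
\end{proof}

We prove (ii) and (iii) first. Call a finite set $F=\{f_1,\dots,f_l\}$ of edges
\emph{empty} if none of its edges is occupied. Removing one edge at a time gives
\begin{equation}\label{empty}
\PP_\Lambda(F\text{ empty})=\prod_{j=1}^l
\Bigl(1+q_{f_j}\bigl(\one_{E\setminus\{f_1,\dots,f_{j-1}\}}\bigr)\Bigr)^{-1}.
\end{equation}
Conditioning on the emptiness of another set $F'$ replaces $E$ by
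$E\setminus F'$. For positive $u$ and $v$, all the numbers $q_{f_j}$ are
non--negative. So if $F$ and $F'$ are at distance $D$, then Lemma~\ref{local}
with $r=1$ yields
$$\bigl|\PP_\Lambda(F\text{ empty}\mid F'\text{ empty})
-\PP_\Lambda(F\text{ empty})\bigr|\le2l\,R^{-D-1}.$$
An event determined by $k$ entries is determined by the at most $4k$ edges at
their cells. By inclusion--exclusion, its indicator is a linear combination of
indicators of events ``$F$ empty'', where $F$ runs over subsets of these edges
and the coefficients are bounded in terms of $k$. This proves (ii).

For (iii), fix a point of the region \eqref{region}. On a small complex
neighbourhood of it, $R$ is at least some constant $R_0>1$. There the factors in
\eqref{empty} are analytic and uniformly bounded, by \eqref{qbound}. By
Lemma~\ref{local}, they converge uniformly as $\Lambda$ increases to $\ZZ^2$, and
the limits do not depend on the sequence. This proves the statements about
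probabilities.

For the free energy, order the edges lexicographically by their midpoints, and
let $E_{\le e}$ be the set of edges of $E$ up to and including $e$. If $n$ cells
have a corner in $\Lambda$, then
$$\log Z_\Lambda=n\log u+\sum_{e\in E}\log\bigl(1+q_e(\one_{E_{\le e}})\bigr).$$
The terms of the sum are uniformly bounded. By Lemma~\ref{local}, the term of $e$
converges uniformly as the distance from $e$ to the boundary of the square grows.
The limit depends only on the class of $e$ under translations by even vectors.
There are four such classes, and all but $o(|\Lambda|)$ edges are far from the
boundary. Hence $|\Lambda|^{-1}\log Z_\Lambda$ converges uniformly on the
neighbourhood, and its limit is analytic.

It remains to prove (i). Fix a site $x$ and a real number $t$ with $e^{|t|}<R$.
Let $\gamma$ be one of the four horizontal or vertical rays starting at $x$.
Since $\kappa$ vanishes outside $\Lambda$, we have
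$\kappa(x)=\sum_f\varepsilon_f$. Here the sum is over the occupied edges crossed
by $\gamma$, and the signs $\varepsilon_f=\pm1$ depend only on $f$ and $\gamma$.
Let $z^\gamma$ be obtained from $\one_E$ by multiplying the coordinate of each
edge $f$ crossed by $\gamma$ by $e^{t\varepsilon_f}$. For $0\le s\le1$ put
$$\Phi(s)=\log Z(sz^\gamma)-\log Z(s\one_E).$$
Then $\Phi(0)=0$, and $e^{\Phi(1)}$ is the expectation of $e^{t\kappa(x)}$ under
$\PP_\Lambda$.

Let $\nu_f(z)=q_f(z)/(1+q_f(z))$. This is the probability that $f$ is occupied
when the balanced sets are weighted by their terms in $Z(z)$. We have
$$s\,\Phi'(s)=\sum_{f\in E}\bigl(\nu_f(sz^\gamma)-\nu_f(s\one_E)\bigr).$$
The term of a set $S$ in $Z(sz^\gamma)$ is $s^{|S|}e^{t\kappa(x)}$ times its term
in $Z(\one_E)$, whichever ray we use. So $\nu_f(sz^\gamma)$ does not depend on
$\gamma$, and we may choose the ray separately for each $f$. We choose a ray that
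points away from $f$, so that all its points are at distance at least $|f-x|$
from $f$. Lemma~\ref{local} with $r=se^{|t|}$ now gives
$$|\nu_f(sz^\gamma)-\nu_f(s\one_E)|\le|q_f(sz^\gamma)-q_f(s\one_E)|
\le2s\,\bigl(e^{|t|}/R\bigr)^{|f-x|+1}.$$
Summing over $f$ and integrating over $s$, we obtain
$$|\Phi(1)|\le2\sum_{f\text{ edge of }\mathcal L}
\bigl(e^{|t|}/R\bigr)^{|f-x|+1}.$$
The right--hand side is finite and does not depend on $x$ or $\Lambda$. Since
$|h(x)|\le2|\kappa(x)|+1$, Markov's inequality for $t$ and $-t$ proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cusp}]
We need nets with a boundary. Draw a net in a disc, and allow additional edges,
called \emph{legs}, that join a vertex to the boundary circle. The legs obey the
same rule at the vertices as the other edges, but carry no variables. For a set
$F$ of legs, let $Z^F(z)$ be the weighted sum over those balanced sets whose legs
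are exactly the elements of $F$.

\begin{lemma}\label{legs}
If $R_p\ge1$ for all vertices and $|z_e|\le1$ for all edges, then
$|Z^F(z)|\le|Z^\emptyset(z)|$ for every set $F$ of legs.
\end{lemma}

\begin{proof}
By continuity we may assume that all $|z_e|<1$. We have $Z^F=0$ unless $F$
contains the same number $\varphi$ of incoming and of outgoing legs. In that case
we can join the outgoing legs of $F$ to the incoming ones by disjoint arcs
outside the disc. Indeed, some outgoing leg is next to an incoming one in the
cyclic order; we join these two and continue with the others.

Delete the legs that are not in $F$. We obtain a net with $\varphi$ new edges,
and we give all of them the same variable $y$. The polynomial of this net has
degree at most $\varphi$ in $y$. Its constant term is $Z^\emptyset(z)$, and the
coefficient of $y^\varphi$ is $Z^F(z)$. By Theorem~\ref{zeros} it has no zeros
with $|y|<1$. Considering the product of its roots gives the inequality.
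\end{proof}

The cells of the rectangle form a net in $\mathcal L$. Its legs are the edges
that separate consecutive boundary sites. Prescribing $g$ amounts to prescribing
the set $F$ of occupied legs, and the flat boundary corresponds to
$F=\emptyset$. Let $\varphi$ be the number of incoming legs in $F$.

We use the weights $(u,R,R,vR^2)$, for which $R_p=1$, and we put $z_e=\zeta$ on
all inner edges. Consider a configuration with $l$ occupied inner edges. The sum
of the numbers $d$ over all cells is $l+\varphi$, so its term in $Z^F$ is
$R^{l+\varphi}\zeta^l$ times its original weight. Therefore
$$Z^F(1/R)=R^\varphi Z^g\qquad\text{and}\qquad Z^\emptyset(1/R)=Z^0 .$$
Each zero entry has $d=1$, so $l\ge m-\varphi$.

The quotient $Z^F(\zeta)/Z^\emptyset(\zeta)$ is analytic in the unit disc by
Theorem~\ref{zeros}, and it is bounded by $1$ by Lemma~\ref{legs}. It vanishes at
$0$ to order at least $m-\varphi$. The Schwarz lemma at $\zeta=1/R$ gives
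$R^\varphi Z^g/Z^0\le R^{\varphi-m}$, which is the first assertion.

For the second, fix a row $i$ and put $s_j=h(i-1,j)+h(i,j)$. We have
$|s_j-s_{j-1}|\le2$, and $s_j=s_{j-1}$ if $a_{ij}\neq0$. Since
$s_N-s_0=2qN+o(N)$, each row contains at least $|q|N-o(N)$ zeros. Likewise each
column contains at least $|p|N-o(N)$ zeros. So we can take
$m=\max(|p|,|q|)N^2-o(N^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{xxz}]
Put $n_j=\frac12-(-1)^jS^z_j$, which has the eigenvalues $0$ and $1$, and let
$\mathcal N=\sum_jn_j$. We label the standard basis vectors by the words
$(n_1,\dots,n_L)$ and write $0$ for the zero word. Conjugating by
$\prod_{j\text{ odd}}2S_j^z$ and adding a constant, we may assume that
$H=\eta\mathcal N+\sum_jH_j$. Here $H_j$ acts on $(n_j,n_{j+1})$, in the basis
$00,11,01,10$, by the first of the two matrices
$$
H_j=\frac12\begin{pmatrix}0&-1&0&0\\-1&0&0&0\\0&0&\Delta&0\\0&0&0&\Delta
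\end{pmatrix},\qquad
T_j=\begin{pmatrix}1&\alpha&0&0\\\alpha&1&0&0\\0&0&\beta&0\\0&0&0&\beta
\end{pmatrix}.
$$
In the second we take $\alpha=\epsilon/2$ and
$\beta=e^{-\epsilon\Delta/2}\sqrt{1-\alpha^2}$, with a small $\epsilon>0$. Then
$T_j=I-\epsilon H_j+O(\epsilon^2)$ and $\alpha^2+\beta^2\le1$. Put
$$T=\prod_{j\text{ even}}T_j\prod_{j\text{ odd}}T_j,\qquad
f_{\sigma\tau}(\zeta)=\bigl((T\zeta^{\mathcal N})^k\,T\bigr)_{\sigma\tau}.$$

We interpret $f_{\sigma\tau}$ as the polynomial of a net with legs. Draw a
vertical line for each $j$, directed upwards for even $j$ and downwards for odd
$j$. Each factor $T_j$ of the product brings the lines $j$ and $j+1$ together at
a vertex, where the two incoming edges are opposite each other. Call a piece of
the line $j$ occupied if $n_j=1$ on it. The six non--zero entries of $T_j$
correspond to the six balanced configurations at the vertex. The weights are
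$u_p=v_p=1$ and, in some order, $\alpha$ and $\beta$ for the two kinds of turns.
Hence $R_p=1$.

The words $\sigma$ and $\tau$ describe the occupied legs. Each of the $k$ factors
$\zeta^{\mathcal N}$ gives the variable $\zeta$ to the edges of one horizontal
cut, and all other edges have the variable $1$. By Lemma~\ref{legs},
$|f_{\sigma\tau}(\zeta)|\le|f_{00}(\zeta)|$ for $|\zeta|\le1$. Also
$f_{00}(0)>0$. Therefore the rational function
$$\psi_{\sigma\tau}
=\frac{f_{\sigma\tau}f_{00}-f_{\sigma0}f_{0\tau}}{f_{00}^2}$$
is bounded by $2$ in the unit disc, and so it is analytic there.

Each of the two products in the numerator is a sum over pairs of configurations.
If a pair has degree less than $k$ in $\zeta$, then at one of the $k$ cuts both
configurations have no occupied edge. Exchanging the two configurations beyond
the first such cut is a weight--preserving bijection between the terms of degree
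less than $k$ of the two products. So $\psi_{\sigma\tau}$ vanishes at $0$ to order
at least $k$, and the Schwarz lemma gives
$|\psi_{\sigma\tau}(\zeta)|\le2|\zeta|^k$.

Now fix $t>0$, put $\epsilon=t/k$ and $\zeta=e^{-\epsilon\eta}$, and let
$k\to\infty$. By the Lie product formula, the matrix $(f_{\sigma\tau})$ tends to
$e^{-tH}$. Thus $e^{-tH}/(e^{-tH})_{00}$ differs from a matrix of rank one by a
matrix whose entries are at most $2e^{-t\eta}$ in absolute value. Its second
singular value is therefore at most $2^{L+1}e^{-t\eta}$. Since
$(e^{-tH})_{00}\le e^{-tE_0}$, we obtain
$$e^{-t(E_1-E_0)}\le2^{L+1}e^{-t\eta}.$$
Letting $t\to\infty$ completes the proof.
\end{proof}

\end{document}
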